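\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Ex}{{\mathbf E}}
\newcommand{\mC}{{\mathcal C}}
\newcommand{\mG}{{\mathcal G}}
\newcommand{\mL}{{\mathcal L}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\mS}{{\mathcal S}}
\newcommand{\mU}{{\mathcal U}}
\newcommand{\mV}{{\mathcal V}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\essup}{ess\,sup}

\begin{document}

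\title[The manifold of chord-arc curves is contractible]
{Large Carleson perturbations of the Cauchy--Riemann system and
contractibility of the manifold of chord-arc curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The chord-arc curves through infinity form an open subset of BMO, on which the
Cauchy integral depends analytically. We prove that this set is connected, which
answers a long-standing question, and that it is in fact contractible. This holds
for the arc-length parametrization, for the conformal parametrization and for
general $A_\infty$ parametrizations. The main step concerns perturbations of the
Cauchy--Riemann system which satisfy Dahlberg's Carleson condition with a large
norm: those with a chord-arc boundary trace form a contractible set. To contract
it, we sort the Whitney boxes by their Carleson depth modulo a large number, and
switch the perturbation off one residue at a time.
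\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The $L_2$ theory of Cauchy--Riemann systems on non-smooth domains started from a
deformation argument. Calder\'on \cite{Ca} estimated the Cauchy integral on a
Lipschitz graph of small slope by moving the graph to a line. Coifman, McIntosh
and Meyer \cite{CMM} removed the smallness, and by David's theorem \cite{Da} the
estimate holds on every chord-arc curve. Thus $L_2$ of such a curve splits into
two Hardy spaces. Coifman and Meyer \cite{CM} took the argument of the tangent as
a coordinate. The chord-arc curves then form an open subset of BMO, on which the
Hardy projections are analytic. It is a long-standing question whether this
manifold is connected, so that all these Hardy splittings are analytic
continuations of the classical one. See \cite{AZ, AG, WM} for discussions.

A question of the same kind is raised by the work of Auscher and Ros\'en
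\cite{AA1, AR}, which is our starting point. They write an elliptic system as a
generalized Cauchy--Riemann system with transversally independent coefficients,
perturbed by a term $\mathcal E$ satisfying the Carleson condition of Dahlberg
\cite{D}. Their \textit{a priori} estimates hold whatever the size of the Carleson
norm. Solvability requires the inversion of an operator $I-S_A$ on weighted
spaces. They achieve this when the norm is small near the boundary, by Fredholm
theory and the method of continuity along the segment from $0$ to $\mathcal E$.
For large norms solvability may fail. One would like to know whether the large
perturbations for which it holds can still be reached by continuity.

The basic case is the Beltrami equation $\bar\partial f=\mu\,\partial f$, and
there the two questions meet. Semmes \cite{Se} proved that $f(\R)$ is a chord-arc
curve if $\mu$ has small Carleson norm. Astala and Gonz\'alez \cite{AG}
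characterized chord-arc curves by the invertibility of $I-\mu S$ on
$L_2(dxdy/|y|)$, where $S$ is the Beurling transform. This operator is the
analogue of $I-S_A$. Coefficients with a large Carleson norm give the larger class
of curves studied by Astala and Zinsmeister \cite{AZ} and by Bishop and Jones
\cite{BJ}. That class is connected, by the paths $t\mu$. But it contains curves of
dimension greater than one \cite{Bi}, and nothing keeps these paths among the
chord-arc curves.

We now fix the notation. For an interval $I=[x,x']$, we write $\av gI$ for the
mean of $g$ over $I$, and
$$
  \gamma[I]:=\frac{\gamma(x')-\gamma(x)}{x'-x}.
$$
The BMO norm is $\|\cdot\|_*$, and BMO is taken modulo constants. An
{\em embedding} is a continuous injective map $\gamma:\R\to\C$. For $1<p<\infty$,
we say that $\gamma$ satisfies $(R_p)$ if it is locally absolutely continuous and
\begin{equation}\tag{$R_p$}
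  \av{|\gamma'|^p}I^{1/p}\le C\,|\gamma[I]|\qquad\text{for all intervals } I.
\end{equation}
This holds for some $p$ if and only if $|\gamma'|$ is an $A_\infty$ weight and
$\gamma(\R)$ is a chord-arc curve, \textit{i.e.}
$\av{|\gamma'|}I\le K|\gamma[I]|$ for all $I$. The least $K$ is the chord-arc
constant. The intervals form a simply connected space, so $I\mapsto\gamma[I]$ has
a continuous logarithm. By $\log\gamma'(x)$ we always mean its limit as $I$
shrinks to $x$. Under $(R_p)$ this function belongs to BMO, and its class
determines $\gamma$ up to a complex affine map.

\begin{defn}
Let $\mS\subset{\rm BMO}(\R;\C)$ be the set of all $\log\gamma'$, where $\gamma$
is an embedding satisfying $(R_p)$ for some $p>1$. The {\em manifold of chord-arc
curves} is
$$
  \mM:=\{b\in{\rm BMO}(\R;\R)\,;\, ib\in\mS\},
$$
which corresponds to parametrization by arc length. Let $\mL\subset\mS$
correspond to those $\gamma$ which are boundary values of a conformal map $\Phi$
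from the upper half plane onto one side of $\gamma(\R)$.
\end{defn}

The space $\mM$ is that of \cite{CM}. The space $\mL$, of the functions
$\log\Phi'$, is the half plane form of the one in \cite{AZ}, and $\mS$ is that of
\cite{Se}. Change of parameter is not continuous in BMO \cite{WM}, so the three
spaces have to be treated separately. Our main result is the following.

\begin{thm}\label{thm:main}
The spaces $\mM$, $\mL$ and $\mS$ are path connected. Moreover, they are
contractible.
\end{thm}

The paths can be chosen with uniform bounds.

\begin{thm}\label{thm:quant}
For each $K$ there is $K'$ with the following property. Any $b\in\mM$ with
chord-arc constant at most $K$ is joined to $0$ by a path $(b_t)_{0\le t\le1}$ in
$\mM$, with chord-arc constants at most $K'$ and
$\|b_t-b_{t'}\|_*\le K'|t-t'|$.
\end{thm}

Thus a chord-arc curve can be straightened, without stretching, at all scales
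simultaneously and at bounded speed. One may compare this with the carpenter's
rule theorem of Connelly, Demaine and Rote \cite{CDR} and its extension to
rectifiable curves by Pardon \cite{Par}. Their motions are expansive, which ours
need not be, but they come with no scale invariant modulus of continuity.

\begin{cor}\label{cor:factor}
For $L\ge1$ and $\epsilon>0$ there is $n$ such that, for each $L$-bi-Lipschitz
map $\gamma:\R\to\C$, there are embeddings
$\gamma_0={\rm id},\gamma_1,\ldots,\gamma_n=\gamma$ for which
$\gamma_j\circ\gamma_{j-1}^{-1}$ is $(1+\epsilon)$-bi-Lipschitz on
$\gamma_{j-1}(\R)$, $1\le j\le n$.
\end{cor}

This is a version for curves of the factorization problem for bi-Lipschitz maps
of the plane, see \cite{FH}. We make no claim about that problem itself.

These results come from a theorem on the coefficients. For a dyadic interval $I$,
let $W_I:=\{x+iy\,;\,x\in I,\ |I|/2<|y|\le|I|\}$. For $\mu\in L_\infty(\C)$ set
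$\mu_I^*:=\essup_{W_I}|\mu|$ and
$$
  \|\mu\|_C^2:=\sup_{I_0}\frac1{|I_0|}\sum_{I\subset I_0}(\mu_I^*)^2|I|,
$$
where $I$ and $I_0$ are dyadic. This is the dyadic form of the modified Carleson
norm used in \cite{AA1, AR}. It dominates $\|\mu\|_\infty$, and defines a Banach
space $\mC$. Let $\mC^-$ be the subspace of the $\mu$ which vanish in the upper
half plane, and $\mC^{\rm sym}$ the real subspace where
$\mu(\bar z)=\overline{\mu(z)}$. For $\|\mu\|_\infty<1$, let $f^\mu$ be the
quasiconformal homeomorphism of $\C$ with $\bar\partial f=\mu\,\partial f$ which
fixes $0$ and $1$, and let $\gamma^\mu:=f^\mu|_\R$. Set
$$
  \mU:=\{\mu\in\mC\,;\,\|\mu\|_\infty<1\},\qquad
  \mG_p:=\{\mu\in\mU\,;\,\gamma^\mu\text{ satisfies }(R_p)\},\qquad
  \mG:=\bigcup_{p>1}\mG_p.
$$
By \cite{FKP} and \cite{JK}, $\mG$ is the set of all $\mu\in\mU$ for which
$f^\mu(\R)$ is a chord-arc curve. We shall not need this fact.

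\begin{thm}\label{thm:coeff}
Let $\mV$ be one of $\mC$, $\mC^-$, $\mC^{\rm sym}$, and let $1<p<\infty$. Then
$\mG_p\cap\mV$ and $\mG\cap\mV$ are open in $\mV$ and contractible.
\end{thm}

Note that the exponent $p$ is preserved. For real equations, this means that the
method of continuity can reach every solvable case in the following class.

\begin{cor}\label{cor:real}
Consider the real, symmetric, uniformly elliptic matrices $A$ on the upper half
plane with $\det A=1$ and $\|A-I\|_C<\infty$, with the distance $\|A-A'\|_C$. For
each $1<p<\infty$, those $A$ for which the $L_p$ Dirichlet problem for
${\rm div}A\nabla u=0$ is solvable form a contractible set.
\end{cor}

We do not know whether analogous statements hold for the systems of \cite{AR} in
higher dimension.

Here is the idea of the proof. Each Whitney box has a depth, which measures the
amount of perturbation lying above it. By the Carleson condition, only an
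exponentially small part of an interval lies below a given depth. We reduce the
depth modulo a large number $N$, and switch $\mu$ off one residue at a time. At
any moment, a vertical line then meets long stretches where the coefficient is
$\mu$, long stretches where it is $0$, and short transitions. On the long
stretches the curve behaves as $f^\mu(\R)$ or as a line, and each transition costs
a fixed factor. There are only two transitions in each period, so the exponential
decay wins if $N$ is large. Arc length is restored at the end by one corrugation.

Several tools are borrowed. The use of Carleson dilatations to deform chord-arc
curves is due to Semmes \cite{Se}. The extension in Section~\ref{sec:trace} is
that of Beurling and Ahlfors \cite{BA}, with an estimate of the type proved by
Fefferman, Kenig and Pipher \cite{FKP}. The depth is a smooth version of the
count of generations in a corona decomposition, and grouping generations is
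familiar from Garnett and Jones \cite{GJ}. Turning a short map into an isometry by
corrugation is the idea of Nash \cite{N} and Kuiper. As far as we know, the
deformation in Section~\ref{sec:deform} is new.

The paper is organized as follows. Section~\ref{sec:prelim} contains two real
variable lemmas. In Section~\ref{sec:local} we show that the shape of
$\gamma^\mu$ near an interval depends mainly on the values of $\mu$ near the
corresponding Whitney box. Section~\ref{sec:trace} relates coefficients and
embeddings. The deformation is constructed and estimated in
Section~\ref{sec:deform}. Theorem~\ref{thm:coeff}, and Theorem~\ref{thm:main} for
$\mS$ and $\mL$, follow in Section~\ref{sec:top}. Theorem~\ref{thm:main} for
$\mM$, Theorem~\ref{thm:quant} and Corollary~\ref{cor:factor} are proved in
Section~\ref{sec:arc}, and Corollary~\ref{cor:real} in Section~\ref{sec:real}.

\section{Embeddings and Carleson sequences}\label{sec:prelim}

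We use freely the John--Nirenberg inequality and the basic properties of
$A_\infty$ weights, including Gehring's lemma. The first lemma contains the known
fact that $\mS$ and $\mM$ are open.

\begin{lem}\label{lem:open}
Let the embedding $\gamma$ satisfy $(R_p)$ with constant $C_0$. There are
$\delta>0$ and $C$, depending only on $p$ and $C_0$, such that for complex $g$
with $\|g\|_*\le\delta$ and all $I$,
\begin{equation}\label{eq:open}
  \av{|\gamma'|\,|e^{g-\av gI}-1|}I\le C\|g\|_*|\gamma[I]|\le\tfrac12|\gamma[I]|.
\end{equation}
A primitive $\tilde\gamma$ of $\gamma'e^g$ is an embedding which satisfies
$(R_{(p+1)/2})$ with constant $C$, and $\log\tilde\gamma'=\log\gamma'+g$.
\end{lem}

\begin{proof}
The inequalities of H\"older and John--Nirenberg give \eqref{eq:open}, and bound
the $L_{(p+1)/2}$ mean of $\tilde\gamma'$ on $I$ by $C|e^{\av gI}\gamma[I]|$. By
\eqref{eq:open} we have $\tilde\gamma[I]=e^{\av gI}\gamma[I](1+z_I)$ with
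$|z_I|\le1/2$. This gives injectivity and $(R_{(p+1)/2})$. The principal logarithm
of $1+z_I$ is continuous in $I$ and tends to $0$ as $I$ shrinks to almost any
point, which proves the last statement.
\end{proof}

For a sequence $c=(c_I)$ of non-negative numbers indexed by the dyadic intervals,
define $\|c\|_C$ as above, with $c_I$ in place of $\mu_I^*$. For two dyadic
intervals set
$$
  D=D(I,J):=\diam(I\cup J),\qquad \varrho=\varrho(I,J):=\frac{|I||J|}{D^2}\le1.
$$
Up to a bounded error, $\log(1/\varrho)$ is the hyperbolic distance between the
upper halves of $W_I$ and $W_J$. Define a sequence $\hat c$ by
$$
  \hat c_I^{\,2}:=\sum_J c_J^2\,\frac{|J|}{D}\,\varrho^{1/8}.
$$

\begin{lem}\label{lem:carleson}
{\rm (i)} If $0<\|c\|_C<\infty$, then for each dyadic $I_0$,
$$
  \Big\langle\exp\Big(\frac1{2\|c\|_C^2}\sum_{I\subset I_0}c_I^21_I\Big)
  \Big\rangle_{I_0}\le2.
$$
{\rm (ii)} We have $\sup\hat c_I\lesssim\sup c_I$ and
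$\|\hat c\|_C\lesssim\|c\|_C$, with absolute constants.
\end{lem}

\begin{proof}
(i) The $n$th power of the sum is at most
$n!\sum c_{I_1}^2\cdots c_{I_n}^21_{I_n}$, where
$I_0\supset I_1\supset\dots\supset I_n$. Summing from the inside, its mean is at
most $n!\|c\|_C^{2n}$.

(ii) Fix $I$. There are $O(2^l)$ intervals $J$ with $D\approx2^j|I|$ and
$|J|\approx2^{-l}D$. Hence
\begin{equation}\label{eq:kernel}
  \sum_{J:\,D\ge\Delta}\frac{|J|}D\varrho^{1/8}\lesssim(|I|/\Delta)^{1/8},
  \qquad\Delta\ge|I|.
\end{equation}
With $\Delta=|I|$ this gives the first bound. Consider
$\sum_{I\subset I_0}\hat c_I^{\,2}|I|$. By \eqref{eq:kernel} with $I$ and $J$
exchanged, the terms with $J\subset3I_0$ contribute
$\lesssim\sum_{J\subset3I_0}c_J^2|J|\lesssim\|c\|_C^2|I_0|$. The other terms have
$D\ge|I_0|$, and contribute
$\lesssim\|c\|_C^2\sum_{I\subset I_0}|I|(|I|/|I_0|)^{1/8}\lesssim\|c\|_C^2|I_0|$.
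\end{proof}

\section{Locality estimates for the Beltrami equation}\label{sec:local}

We recall three facts, all of which are in \cite[Ch.~3 and 5]{AIM}. Let
$\|\mu\|_\infty\le k<1$. In this section, constants depend only on $k$.
\begin{itemize}
\item[(Q1)] The maps $f=f^\mu$ form a compact family of homeomorphisms for locally
uniform convergence. With $\theta=\frac{1-k}{1+k}$ and $t=|z-w|/|z'-w|$, we have
$$
  |f(z)-f(w)|\le C\max(t^\theta,t^{1/\theta})\,|f(z')-f(w)|.
$$
\item[(Q2)] $f^{\mu+\zeta\nu}(z)$ is continuous in $(\zeta,z)$ and holomorphic in
$\zeta$, as long as $\|\mu+\zeta\nu\|_\infty<1$.
\item[(Q3)] There is $r=r(k)\in(2,3]$ such that, if $\mu$ vanishes outside the
unit disk, some homeomorphic solution $P$ of the Beltrami equation on $\C$
satisfies $\sup_z|P(z)-z|\le C\|\mu\|_r$.
\end{itemize}
In (Q3), $r$ is chosen with $k\|S\|_{L_r\to L_r}<1$, and $P(z)-z$ is the Cauchy
transform of $(I-\mu S)^{-1}\mu$.

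If $I$ has left and right halves $I_-$ and $I_+$, define $s_\mu(I)\in\C$ by
\begin{equation}\label{eq:s}
  \gamma^\mu[I_-]=2s_\mu(I)\,\gamma^\mu[I],\qquad\text{so that}\qquad
  \gamma^\mu[I_+]=2(1-s_\mu(I))\,\gamma^\mu[I].
\end{equation}
Thus $s_0(I)=1/2$ and $s_\mu([0,1])=f^\mu(1/2)$. By (Q1), $|s_\mu(I)|\approx1$ and
$|1-s_\mu(I)|\approx1$.

\begin{prop}\label{prop:local}
Assume that $\|\mu\|_\infty,\|\nu\|_\infty\le k$ and that
$\mu_J^*,\nu_J^*\le c_J$ for all $J$. Then for each dyadic $I$,
\begin{equation}\label{eq:size}
  |s_\mu(I)-\tfrac12|\le C\hat c_I.
\end{equation}
There is $\kappa=\kappa(k)>0$ such that, if $\mu=\nu$ on every $W_J$ with
$\varrho(I,J)\ge\epsilon$, then
\begin{equation}\label{eq:local}
  |s_\mu(I)-s_\nu(I)|\le C\epsilon^\kappa\hat c_I.
\end{equation}
\end{prop}

It is essential that both small factors appear in \eqref{eq:local}. The proof
requires two lemmas. The first is a decay estimate of Campanato type. Write
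$B_R:=\{|z|\le R\}$.

\begin{lem}\label{lem:decay}
Let $h=f^\mu$ with $\|\mu\|_\infty\le k$, and set
$$
  \beta(R):=\frac{\min_{\lambda\in\C}\max_{B_R}|h(z)-\lambda z|}{\max_{B_R}|h|},
  \qquad m(R):=\Big(R^{-2}\int_{B_R}|\mu|^r\Big)^{1/r}.
$$
There is $\sigma=\sigma(k)\in(0,1)$ such that
$\beta(R)^2\lesssim\sum_{j\ge1}\sigma^{j/2}m(\sigma^{-j}R)^2$ for all $R>0$.
\end{lem}

\begin{proof}
Since $\beta\le1$, it suffices by iteration and Cauchy--Schwarz to prove
\begin{equation}\label{eq:step}
  \beta(\sigma R)\le\sigma^{1/2}\beta(R)+Cm(R).
\end{equation}
Rescale so that $R=1$ and $\max_{B_1}|h|=1$. We may assume that $m:=m(1)$ is
smaller than any given constant depending on $k$ and $\sigma$. Let $P$ be given by
(Q3) for $\mu1_{B_1}$, so that $|P(z)-z|\le Cm<1/8$. Then $H:=h\circ P^{-1}$ is
conformal and bounded by $1$ on $B_{7/8}$. Therefore
$$
  |h-H|=|H\circ P-H|\le Cm\qquad\text{on }B_{1/2}.
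$$
The set $H(B_{5/8})$ contains $h(B_{1/2})$, which has diameter $\gtrsim1$ by (Q1).
Koebe's distortion theorem gives $|H'(0)|\gtrsim1$. Let $\sigma\le1/4$. By
Cauchy's estimate,
$\max_{B_\sigma}|h|\ge\sigma|H'(0)|-Cm\gtrsim\sigma$.

For the optimal $\lambda$ we have $|H(z)-\lambda z|\le\beta(1)+Cm$ on $B_{1/2}$,
and $|H(0)|\le Cm$. Taylor expansion of $H(z)-\lambda z$ gives
$|h(z)-H'(0)z|\le C\sigma^2\beta(1)+Cm$ on $B_\sigma$. Thus
$\beta(\sigma)\le C\sigma\beta(1)+Cm/\sigma$, with $C$ independent of $\sigma$.
Choosing $\sigma$ small proves \eqref{eq:step}.
\end{proof}

\begin{lem}\label{lem:lip}
If $\|\mu\|_\infty\le1/31$ and $\|\nu\|_\infty\le k$, then
$$
  |s_\nu(I)-s_\mu(I)|^2\lesssim
  \sum_J\big((\nu-\mu)_J^*\big)^2\,\frac{|J|}D\,\varrho^{1/4}.
$$
\end{lem}

\begin{proof}
After an affine change of variable, applied also to the dyadic grid, we have
$I=[0,1]$. Let $f:=f^\mu$ and $h:=f^\nu\circ f^{-1}$. The map $h$ fixes $0$ and
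$1$. Its Beltrami coefficient is bounded by a constant $k_1(k)<1$, and at $f(z)$
it has modulus $|\nu-\mu|/|1-\bar\mu\nu|\le2|\nu-\mu|(z)$. We apply
Lemma~\ref{lem:decay} to $h$. Fix an absolute constant $R_0\ge1$ with
$|s_\mu(I)|\le R_0$. Since $h(1)=1$,
$$
  |s_\nu(I)-s_\mu(I)|=|h(s_\mu(I))-s_\mu(I)|\lesssim\beta(R_0).
$$

For $R\ge R_0$ let $\rho:=\max_{B_R}|f^{-1}|$. We use (Q1) for $f$ and $f^{-1}$
with $\theta=15/16$. It shows that $1\le\rho\lesssim R^2$, and that
$$
  |f(z)-f(w)|\lesssim R\,(|z-w|/\rho)^{15/16},\qquad z,w\in B_{4\rho}.
$$
If $f(W_J)$ meets $B_R$, then $W_J\subset B_{4\rho}$ and $D\le6\rho$. So the area
of $f(W_J)$ is $\lesssim R^2(|J|/D)^{15/8}$, and $D\le CR^2$. As $2<r\le3$, we
obtain
\begin{align*}
  m(R)^2&\lesssim
  \Big(\sum_{D\le CR^2}\big((\nu-\mu)_J^*\big)^r(|J|/D)^{15/8}\Big)^{2/r}\\
  &\le\sum_{D\le CR^2}\big((\nu-\mu)_J^*\big)^2(|J|/D)^{5/4}.
\end{align*}
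Insert this in Lemma~\ref{lem:decay} with $R=\sigma^{-j}R_0$. A given $J$ occurs
only for those $j$ with $\sigma^{j/2}\lesssim D^{-1/4}$. Since
$(|J|/D)^{5/4}D^{-1/4}=(|J|/D)\varrho^{1/4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Lemma~\ref{lem:lip} for the pair $0,\mu$ gives \eqref{eq:size}. For
\eqref{eq:local} we may assume $k\ge1/2$. By (Q2), the function
$F(\zeta):=s_{\zeta\mu}(I)-s_{\zeta\nu}(I)$ is holomorphic for $|\zeta|<1/k$. On
$|\zeta|=k^{-1/2}$ we have $|F|\lesssim\hat c_I$, by \eqref{eq:size} with
$\sqrt k$ in place of $k$. On $|\zeta|=1/31$, Lemma~\ref{lem:lip} applies. Only
terms with $\varrho<\epsilon$ occur, so $|F|\lesssim\epsilon^{1/16}\hat c_I$
there. Hadamard's three circles theorem gives the required bound for $F(1)$.
\end{proof}

\section{Traces and extensions}\label{sec:trace}

The results of this section are known in closely related forms, see
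\cite{Se, FKP, AZ, WM}. We prove the versions needed for the norm $\|\cdot\|_C$.

\subsection{Traces}

Let $L_\mu(I)$ be the continuous logarithm of $\gamma^\mu[I]$ which vanishes at
$I=[0,1]$.

\begin{prop}\label{prop:trace}
For $\mu\in\mU$, the limit $\Lambda\mu(x)$ of $L_\mu(I)$, as the dyadic interval
$I$ shrinks to $x$, exists almost everywhere. The map $\Lambda:\mU\to{\rm BMO}$ is
Lipschitz on each set $\{\|\mu\|_\infty\le k,\ \|\mu\|_C\le M\}$ with $k<1$. If
$\mu\in\mG$, then $\Lambda\mu=\log(\gamma^\mu)'\in\mS$.
\end{prop}

\begin{proof}
Let $c_I:=\mu_I^*$. By rescaling and compactness in (Q1), we have
$|L_\mu(I)-L_\mu(I')|\lesssim1$ if $I'$ is a half of $I$, or an adjacent interval
of the same length. We claim that $\Delta_\pm:=L_\mu(I_\pm)-L_\mu(I)$ satisfy
\begin{equation}\label{eq:incr}
  |\Delta_\pm|\lesssim\hat c_I,\qquad|\Delta_++\Delta_-|\lesssim\hat c_I^{\,2}.
\end{equation}
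It suffices to check this when $\hat c_I$ is small. Then by \eqref{eq:size},
$s_{t\mu}(I)$ stays near $1/2$ for $0\le t\le1$. By continuity in $t$, $\Delta_-$
and $\Delta_+$ are the principal logarithms of $2s$ and $2(1-s)$, where
$s=s_\mu(I)$. Their sum is $\log(1-(2s-1)^2)$, and \eqref{eq:incr} follows.

Fix a dyadic $I_0$, and let $I_n(x)$ be its subinterval of generation $n$ which
contains $x$. By \eqref{eq:incr}, $L_\mu(I_n)-L_\mu(I_0)$ is a martingale with
increments $O(\hat c_{I_j})$, plus a sum of terms $O(\hat c_{I_j}^{\,2})$. By
Lemma~\ref{lem:carleson}(ii) it converges almost everywhere and in $L_1(I_0)$, and
its mean absolute value is at most $C(k,M)$. Any interval is covered by two
adjacent dyadic intervals of equal and comparable length, so
$\|\Lambda\mu\|_*\le C(k,M)$.

Let $\|\nu\|_C=1$, and let $\psi$ have mean zero with $|\psi|\le1_I/|I|$. For
$|\zeta|<(1-k)/2$, the function $\zeta\mapsto\int\psi\,\Lambda(\mu+\zeta\nu)$ is a
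pointwise limit of holomorphic functions bounded by $C(k,M)$. So it is
holomorphic, and its derivative at $0$ is bounded by $C(k,M)$. Such $\psi$ norm
BMO and the set in the statement is convex, so the Lipschitz bound follows. The
last assertion is the definition of $\log\gamma'$.
\end{proof}

\subsection{Extensions}

Let $\log\gamma'\in\mS$. Let $\Phi_+$ and $\Phi_-$ be conformal maps, fixing
$\infty$, from the upper and lower half planes onto the left and right sides of
$\gamma(\R)$. The increasing homeomorphisms $h_\pm:=\Phi_\pm^{-1}\circ\gamma$ of
$\R$ are determined up to real affine maps. We use two known theorems.
\begin{itemize}
\item[(C1)] The $h_\pm$ are locally absolutely continuous and
$h_\pm'\in A_\infty$, with constants depending only on the exponent and the
constant in $(R_p)$. This is Lavrentiev's theorem, see \cite{JK}, combined with
the transitivity of the $A_\infty$ relation.
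\item[(C2)] The maps $\log\gamma'\mapsto\log h_\pm'$ are continuous from $\mS$ to
BMO. This is due to Coifman and Meyer \cite{CM} on $i\mM$. On all of $\mS$ it is
contained in the main theorem of Wei and Matsuzaki \cite{WM}, with the
description of the topology of the BMO Teichm\"uller space in \cite{SW}.
\end{itemize}
We need (C2) only for contractibility. It plays no role in the proofs of path
connectedness and of Theorems~\ref{thm:quant} and \ref{thm:coeff}.

\begin{prop}\label{prop:ext}
There is a continuous map $\Sigma:\mS\to\mG$ such that, for
$\mu=\Sigma(\log\gamma')$, we have $\gamma^\mu=\gamma$ up to a complex affine map.
In particular $\Lambda\circ\Sigma={\rm id}$. We have $\Sigma(\mL)\subset\mC^-$. If
$\gamma$ satisfies $(R_p)$ with constant $C_0$, then $\|\mu\|_\infty\le k<1$ and
$\|\mu\|_C\le M$, with $k$ and $M$ depending only on $p$ and $C_0$.
\end{prop}

\begin{lem}\label{lem:beta}
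Let $v\in A_\infty$, let $|F|\le v$, and let $h$ be a primitive of $F$. Let
$\ell_I$ be the affine function equal to $h$ at the endpoints of $I$, and set
$\beta_I:=\sup_I|h-\ell_I|/v(I)$, where $v(I):=\int_Iv$. Then in any dyadic grid,
$\|(\beta_I)\|_C$ is bounded in terms of the $A_\infty$ constants of $v$.
\end{lem}

\begin{proof}
Put $\delta_J:=|\int_{J_+}F-\int_{J_-}F|/v(J)$. Any $u\in A_\infty$ satisfies
Buckley's inequality \cite{Bu},
$$
  \sum_{J\subset I_0}\frac{(u(J_+)-u(J_-))^2}{u(J)}
  \lesssim\int_{I_0}u\log\frac u{\av u{I_0}}\lesssim u(I_0),
$$
which follows by telescoping from the convexity of $t\log t$. Applying it to $v$,
$2v+\re F$ and $2v+\im F$ gives
$\sum_{J\subset I_0}\delta_J^2v(J)\lesssim v(I_0)$.

Successive linear interpolation shows that
$|h-\ell_I|(x)\le\sum_{x\in J\subset I}\delta_Jv(J)$. Since $v(J)$ decays
geometrically along dyadic chains, we get
$\beta_I^2\lesssim\sum_{J\subset I}\delta_J^2(v(J)/v(I))^{3/2}$, and then
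$\sum_{I\subset I_0}\beta_I^2v(I)\lesssim v(I_0)$. Finally, $|I|/v(I)$ is the mean
of $1/v$ over $I$ for the measure $v\,dx$. With $M_v$ the corresponding dyadic
maximal operator on $I_0$, Carleson's lemma gives
$$
  \sum_{I\subset I_0}\beta_I^2|I|\lesssim\int_{I_0}M_v(1/v)\,v\,dx\lesssim|I_0|,
$$
because $1/v$ satisfies a reverse H\"older inequality for $v\,dx$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
(i) For a primitive $h$ of a locally integrable function $F$, set
$$
  H(x+iy):=\frac12\int_{-1}^1h(x+ty)(1+2i\,{\rm sgn}\,t)\,dt.
$$
This extends $h$, and it extends an affine function to a complex affine one. For
$y\ne0$,
$$
  \bar\partial H=\frac14\int_{-1}^1F(x+ty)(1+it)(1+2i\,{\rm sgn}\,t)\,dt,
$$
and $\partial H$ is the same expression with $1-it$ in place of $1+it$. If
$F=w\in A_\infty$, the theorem of Beurling and Ahlfors \cite{BA} shows that $H$ is
a quasiconformal homeomorphism of each half plane, with dilatation controlled by
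the doubling constant of $w$. In this case, with $I_z:=[x-|y|,x+|y|]$, we have
$2|\partial H(z)|\ge\re\partial_xH(z)=\av w{I_z}$.

Now let $F=we^g$, where $g$ is complex and $\|g\|_*\le\delta$, and let $v:=|F|$.
If $\delta$ is small, Lemma~\ref{lem:open} for a primitive of $w$ shows that
$v\in A_\infty$ uniformly, and that
$$
  |\partial H(z)|\ge\tfrac14|e^{\av g{I_z}}|\av w{I_z}\gtrsim\av v{I_z}.
$$
The kernel of $\bar\partial H$ has mean zero and bounded variation. Integration by
parts gives $|\bar\partial H(z)|\lesssim|y|^{-1}\sup_{I_z}|h-\ell|$ for any affine
$\ell$. If $z\in W_I$ then $I_z\subset3I$, and $3I$ lies in an interval $I'$ of
comparable length from one of two fixed dyadic grids. Hence
$\mu_g:=\bar\partial H/\partial H$ satisfies $(\mu_g)_I^*\lesssim\beta_{I'}$. By
Lemma~\ref{lem:beta}, $\|\mu_g\|_C\le C$, where $\delta$ and $C$ depend only on
the $A_\infty$ constants of $w$.

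For fixed $z$, $\mu_{\zeta g}(z)$ is holomorphic in $\zeta$. Cauchy's formula on
the circle $|\zeta|=\delta/\|g\|_*$ and Minkowski's inequality give
$\|\mu_g-\mu_0\|_C\lesssim\|g\|_*$ for $\|g\|_*\le\delta/2$. So the Beltrami
coefficient of $H$ depends continuously on $\log w$.

(ii) Let $H_\pm$ be the extensions of $h_\pm$. Define $f:=\Phi_\pm\circ H_\pm$ on
the upper and lower half planes. This is a homeomorphism of $\C$ which extends
$\gamma$. It is quasiconformal off $\R$, hence on $\C$. Let $\Sigma(\log\gamma')$
be its Beltrami coefficient, which is that of $H_\pm$ in the respective half
plane. The bounds follow from (C1) and (i), and continuity from (C2) and (i). If
$\log\gamma'\in\mL$, then $h_+$ is affine, so the coefficient vanishes in the
upper half plane.
\end{proof}

\section{Deformation of the coefficients}\label{sec:deform}

We now come to the main estimate. It uses a discrete form of $(R_p)$ which makes
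sense before absolute continuity is known.

\begin{defn}
Let $q\in\R$. We say that $\mu\in\mU$ satisfies $(P_q)$ with constant $M$ if
\begin{equation}\tag{$P_q$}
  \sum_J|\gamma^\mu[J]|^q\,|J|\le M\,|\gamma^\mu[I]|^q\,|I|
\end{equation}
for every dyadic $I$ and every finite partition of $I$ into dyadic intervals $J$.
\end{defn}

\begin{lem}\label{lem:PR}
For $q>1$, $\mu$ satisfies $(P_q)$ if and only if $\mu\in\mG_q$. If both $(P_q)$
and $(P_{-q})$ hold, then $|(\gamma^\mu)'|^q\in A_2$. The resulting constants
depend only on $q$, $\|\mu\|_\infty$ and the given constants.
\end{lem}

\begin{proof}
Write $\gamma=\gamma^\mu$. Jensen's inequality shows that $(R_q)$ implies $(P_q)$.
Conversely, under $(P_q)$ the dyadic martingale $\gamma[I_n(x)]$ is bounded in
$L_q(I_0)$. So it converges in $L_q$ to some $F$ with $\av FJ=\gamma[J]$ for all
dyadic $J\subset I_0$. By continuity, $\gamma$ is a primitive of $F$. Fatou's lemma
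now gives $\av{|\gamma'|^{\pm q}}I\le M|\gamma[I]|^{\pm q}$ for dyadic $I$,
whenever $(P_{\pm q})$ holds. A general interval is covered by two dyadic
intervals of comparable length, and the three chords are comparable by (Q1).
\end{proof}

\subsection{The depth function}

Fix a sequence $c$ with $c_I\le1$ and $\|c\|_C<\infty$. For $n\in\Z$ set
$$
  g_n(x):=\sum_{|I|=2^{-n}}\hat c_I^{\,2}\,\Big(1-\frac{\dist(x,I)}{|I|}\Big)_+.
$$
By Lemma~\ref{lem:carleson}(ii), $0\le g_n\le C$ and $g_n$ is $C2^n$-Lipschitz,
with $C$ absolute. Define functions $d_n$, $n\in\Z$, by
$$
  d_0(x):=\sum_{n<0}(g_n(x)-g_n(0)),\qquad d_{n+1}=d_n+g_n.
$$
Then $d_n(x)-d_n(x')=\sum_{j<n}(g_j(x)-g_j(x'))$, so $d_n$ is $C2^n$-Lipschitz.
The {\em depth} of a dyadic interval $I$ of length $2^{-n}$ and center $x_I$ is
$d(I):=d_n(x_I)$. With absolute constants, we have
\begin{gather}
  |d(I)-d_n(x)|\le C,\qquad\hat c_I^{\,2}\le d_{n+1}(x)-d_n(x)\le C,
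  \qquad x\in I,\label{eq:d1}\\
  |d(I)-d(J)|\le C\big(1+\log(1/\varrho(I,J))\big).\label{eq:d2}
\end{gather}
For \eqref{eq:d2}, compare both depths with $d_l(x_I)$, where
$2^{-l}\approx D(I,J)$.

For $N\ge1$ and $0\le t\le N+1$, let $m_t:\R\to[0,1]$ be the $N$-periodic function
with
$$
  m_t(\xi):=\min(1,(t-\xi)_+),\qquad0\le\xi<N.
$$
Our deformation is
\begin{equation}\label{eq:deform}
  \mu^{t,N}:=m_t(d(J))\,\mu\qquad\text{on }W_J.
\end{equation}
It is linear in $\mu$, and preserves $\mC^-$ and $\mC^{\rm sym}$. We have
$|\mu^{t,N}|\le|\mu|$ and
\begin{equation}\label{eq:path}
  \mu^{0,N}=0,\qquad\mu^{N+1,N}=\mu,\qquad
  \|\mu^{t,N}-\mu^{t',N}\|_C\le|t-t'|\,\|\mu\|_C.
\end{equation}

\subsection{The main estimate}

\begin{thm}\label{thm:est}
Let $q\in\R$, $0<\vartheta<1$, $k<1$ and $M\ge1$. There are $\delta>0$ and $M'$,
depending only on these numbers, with the following property. Assume that
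$\|\mu\|_\infty\le k$, that $\|\mu\|_C\le M$, and that $\mu$ satisfies $(P_q)$
with constant $M$.
\begin{itemize}
\item[{\rm (a)}] If $\|\nu-\mu\|_C<\delta$, then $\nu$ satisfies
$(P_{\vartheta q})$ with constant $M'$.
\item[{\rm (b)}] Let the depth be defined by a sequence $c$ with
$\mu_J^*\le c_J\le1$ and $\|c\|_C\le M_1$. If
$N\ge N_0(q,\vartheta,k,M,M_1)$, then $\mu^{t,N}$ satisfies $(P_{\vartheta q})$
with constant $M'$ for all $t\in[0,N+1]$.
\end{itemize}
\end{thm}

It will matter in Section~\ref{sec:arc} that $M'$ depends neither on $M_1$ nor on
$N$.

Fix a dyadic $I_0$, regard it as a probability space with the dyadic filtration,
and write $\Ex$ for the mean over $I_0$. As before, $I_j=I_j(x)$ is the
subinterval of generation $j$ containing $x$. Finite dyadic partitions of $I_0$
correspond to bounded stopping times $\tau$. We first compare a coefficient $\nu$
with one that switches between $\mu$ and $0$.

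\begin{lem}\label{lem:switch}
Let $\mu$ be as in Theorem~\ref{thm:est} and $\|\nu\|_\infty\le(1+k)/2$. Let
$\alpha$ be a sequence with
$|s_\mu(I)-\frac12|+|s_\nu(I)-\frac12|\le\alpha_I$. Let $\chi_j\in\{0,1\}$ depend
only on $I_j$, and let $n_\chi$ be the number of maximal runs of ones in
$\chi_0,\chi_1,\ldots$. Set
$$
  e_j:=|s_\nu(I_j)-s_{\chi_j\mu}(I_j)|,\qquad V:=\sum_{j\ge0}e_j\alpha_{I_j}.
$$
Then there is $C_1=C_1(q,\vartheta,k,M)$ such that, for all bounded stopping times
$\tau$,
$$
  \Ex\,\big|\gamma^\nu[I_\tau]/\gamma^\nu[I_0]\big|^{\vartheta q}
  \le\Ex\,e^{C_1(n_\chi+V)}.
$$
\end{lem}

\begin{proof}
Let $X_n:=\log|\gamma^\mu[I_n]/\gamma^\mu[I_0]|$, and define $Y_n$ in the same way
with $\nu$. Split
$$
  Y_n=T_n+E_n,\qquad T_n:=\sum_{j<n}\chi_j(X_{j+1}-X_j).
$$

(i) Let $\sigma_i$ be the first index of the $i$th run of ones, and $\tau_i$ the
first index after this run, both truncated at $\tau$. These are stopping times,
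and $T_\tau=\sum_i(X_{\tau_i}-X_{\sigma_i})$. Given $I_{\sigma_i}$, the
conditional mean of $e^{q(X_{\tau_i}-X_{\sigma_i})}$ is at most $M$ by $(P_q)$, and
it equals $1$ if $\sigma_i=\tau$. At most $n_\chi$ indices have $\sigma_i<\tau$.
Conditioning successively, we get
\begin{equation}\label{eq:T}
  \Ex\big(e^{qT_\tau}M^{-n_\chi}\big)\le1.
\end{equation}

(ii) Write $s=s_\nu(I_j)$ and $s'=s_{\chi_j\mu}(I_j)$, so that $s'=1/2$ if
$\chi_j=0$. By \eqref{eq:s}, $E_{j+1}-E_j$ equals $\log|s/s'|$ and
$\log|(1-s)/(1-s')|$ on the two halves of $I_j$. Both values are $O(e_j)$. Their
mean is $O(e_j\alpha_{I_j})$, because
$$
  s(1-s)-s'(1-s')=(s-s')(1-s-s').
$$
Since $e_j\le\alpha_{I_j}$ and $\cosh x\le e^{x^2/2}$, the mean of
$e^{\lambda(E_{j+1}-E_j)}$ over $I_j$ is at most $\exp(C_\lambda e_j\alpha_{I_j})$
for each $\lambda\in\R$, where $C_\lambda$ depends only on $\lambda$ and $k$. So
$\exp(\lambda E_n-C_\lambda\sum_{j<n}e_j\alpha_{I_j})$ is a supermartingale, and
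\begin{equation}\label{eq:E}
  \Ex\,e^{\lambda E_\tau-C_\lambda V}\le1.
\end{equation}

(iii) We may assume that $n_\chi+V$ is finite almost everywhere. With
$\vartheta':=(1-\vartheta)/2$ and $\lambda:=\vartheta q/\vartheta'$, we have
$$
  e^{\vartheta qY_\tau}=\big(e^{qT_\tau}M^{-n_\chi}\big)^\vartheta
  \big(e^{\lambda E_\tau-C_\lambda V}\big)^{\vartheta'}
  \big(M^{n_\chi\vartheta/\vartheta'}e^{C_\lambda V}\big)^{\vartheta'}.
$$
H\"older's inequality, \eqref{eq:T} and \eqref{eq:E} prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
In both cases it suffices to bound $\Ex\,e^{C_1(n_\chi+V)}$, uniformly in $I_0$,
for a suitable choice of $\chi$ and $\alpha$.

(a) Write $\nu=\mu+\zeta_0\nu_0$ with $\|\nu_0\|_C=1$ and
$|\zeta_0|<\delta\le(1-k)/2$. Let $c_J:=\mu_J^*+(\nu_0)_J^*$, so that
$\|c\|_C\le M+1$. By \eqref{eq:size},
$|s_{\mu+\zeta\nu_0}(I)-\frac12|\le C\hat c_I$ for $|\zeta|\le(1-k)/2$. The Schwarz
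lemma gives $|s_\nu(I)-s_\mu(I)|\le C\delta\hat c_I$. Take $\chi_j=1$ and
$\alpha=C\hat c$. Then $n_\chi=1$ and $V\le C\delta\sum_j\hat c_{I_j}^{\,2}$. For
small $\delta$, Lemma~\ref{lem:carleson} gives the bound.

(b) Let $\nu:=\mu^{t,N}$ and $|I_0|=2^{-n_0}$. Let $\hat\mu$ be the sequence
obtained by applying the hat operation to $(\mu_J^*)$. Thus $\hat\mu\le\hat c$, and
by \eqref{eq:size} we may take $\alpha=C\hat\mu$. On $I_0$, set
$$
  G_0:=\sum_{j\ge0}\hat\mu_{I_j}^2,\qquad G:=\sum_{n\ge n_0}g_n.
$$
On $I_j$, the function $g_{n_0+j}$ is at most the sum of $\hat c^{\,2}$ over $I_j$
and its two neighbours. So Lemma~\ref{lem:carleson} gives, with $C$ absolute,
\begin{equation}\label{eq:exp}
  \Ex\,e^{G_0/(CM^2)}\le2,\qquad\Ex\,e^{G/(CM_1^2)}\le2.
\end{equation}

Let $\bar d_j:=\max_{i\le j}d(I_i)$. This depends only on $I_j$, and is
non-decreasing in $j$. By \eqref{eq:d1} it differs from both $d(I_j)$ and
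$d_{n_0+j}(x)$ by at most an absolute constant. Define $\chi_j:=1$ if
$m_t(\bar d_j)>0$, and $\chi_j:=0$ otherwise. The $\bar d_j$ lie in an interval of
length $G+C$, and $\{m_t>0\}=[0,t)+N\Z$. Hence
\begin{equation}\label{eq:runs}
  n_\chi\le C(1+G/N).
\end{equation}

Let $Z:=N\Z\cup(t+N\Z)$. On each component of $\{\dist(\cdot,Z)>1\}$, the function
$m_t$ is identically $0$ or identically $1$. Given $\epsilon\in(0,1)$, use
\eqref{eq:d2} to choose $R=R(\epsilon)$ such that $|d(J)-d(I)|\le R-1$ whenever
$\varrho(I,J)\ge\epsilon$, and such that $|\bar d_j-d(I_j)|\le R-1$.

Suppose first that $\dist(d(I_j),Z)>R$. Then $\nu=\chi_j\mu$ on every $W_J$ with
$\varrho(I_j,J)\ge\epsilon$. By \eqref{eq:local},
$e_j\le C\epsilon^\kappa\hat\mu_{I_j}$. These indices contribute at most
$C\epsilon^\kappa G_0$ to $V$.

For the other indices we use
$$
  e_j\alpha_{I_j}\le C\hat c_{I_j}^{\,2}\le C\big(d_{n_0+j+1}(x)-d_{n_0+j}(x)\big),
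$$
and the fact that $d_{n_0+j}(x)$ is within $R+C$ of a point of $Z$. The sequence
$d_n(x)$ is non-decreasing with bounded steps. So each point of $Z$ accounts for
at most $C(R+1)$ in $V$. The sequence stays in an interval of length $G$, so at
most $C_\epsilon(1+G/N)$ points of $Z$ are involved. With \eqref{eq:runs}, we
conclude that
$$
  n_\chi+V\le C\epsilon^\kappa G_0+C_\epsilon(1+G/N),
$$
where $C$ depends only on $k$, and $C_\epsilon$ only on $k$ and $\epsilon$.
Therefore
$$
  \Ex\,e^{C_1(n_\chi+V)}\le e^{C_1C_\epsilon}
  \big(\Ex\,e^{2C_1C\epsilon^\kappa G_0}\big)^{1/2}
  \big(\Ex\,e^{2C_1C_\epsilon G/N}\big)^{1/2}.
$$
By \eqref{eq:exp} we can choose $\epsilon=\epsilon(q,\vartheta,k,M)$ so that the
first mean on the right is at most $2$. Then we choose $N_0$ so that the second is
at most $2$ for $N\ge N_0$. This gives the bound $2e^{C_1C_\epsilon}$, which is
independent of $M_1$ and $N$.
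\end{proof}

\section{Contractibility of the sets of coefficients}\label{sec:top}

We use the theorem of Palais \cite{Pa}: a non-empty open subset of a Banach space
is contractible if every continuous map from a sphere $S^m$, $m\ge0$, into it is
homotopic to a constant.

\begin{proof}[Proof of Theorem~\ref{thm:coeff}]
Let $\mu\in\mG_p$. By Gehring's lemma, $\mu\in\mG_q$ for some $q>p$. By
Lemma~\ref{lem:PR} and Theorem~\ref{thm:est}(a), $(P_{(p+q)/2})$ holds uniformly
near $\mu$. Thus $\mG_p$ is open.

Let $\xi\mapsto\mu_\xi$ be continuous from $S^m$ to $\mG_p\cap\mV$. Its range is
compact. So there are $q>p$, $k<1$ and $M$ for which the hypotheses of
Theorem~\ref{thm:est} hold throughout a neighbourhood of this range. Triangulate
$S^m$, and let $\nu_\xi$ be the piecewise affine map which agrees with $\mu_\xi$
at the vertices. If the triangulation is fine enough, the segments from $\mu_\xi$
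to $\nu_\xi$ lie in that neighbourhood. Define
\begin{equation}\label{eq:majorant}
  c_J:=\max\{(\mu_\xi)_J^*\,;\,\xi\text{ is a vertex}\}.
\end{equation}
Then $\|c\|_C<\infty$, and $(\nu_\xi)_J^*\le c_J\le1$ for all $\xi$. We use the
depth defined by this one sequence for the whole family. By \eqref{eq:path},
$(\xi,t)\mapsto\nu_\xi^{t,N}$ is a homotopy in $\mV$ from $0$ to $\nu_\xi$. By
Theorem~\ref{thm:est}(b) with $\vartheta=p/q$, it stays in $\mG_p$ if $N$ is
large. Hence $\mG_p\cap\mV$ is contractible.

The open sets $\mG_p$ increase as $p$ decreases, so a compact subset of $\mG$ lies
in one of them. This gives the result for $\mG\cap\mV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\mS$ and $\mL$]
By Propositions~\ref{prop:trace} and \ref{prop:ext}, $\Lambda$ maps $\mG$
continuously onto $\mS$, and $\mG\cap\mC^-$ onto $\mL$. So $\mS$ and $\mL$ are path
connected. If $\Psi_t$ is a contraction of $\mG$, or of $\mG\cap\mC^-$, then
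$\Lambda\circ\Psi_t\circ\Sigma$ is a contraction of $\mS$, or of $\mL$.
\end{proof}

\section{Return to arc length}\label{sec:arc}

The paths just constructed do not preserve the condition $|\gamma'|=1$. We restore
it in two steps. First we make $\log|\gamma'|$ bounded. For this we use the
following form of the theorem of Garnett and Jones \cite{GJ}:
\begin{equation}\label{eq:GJ}
  w\in A_2\quad\Longrightarrow\quad\log w=u+g,\quad u\in L_\infty,\quad
  \|g\|_*\le C_*.
\end{equation}
Here $u$ and $g$ are real, $C_*$ is absolute, and $\|u\|_\infty$ is controlled by
the $A_2$ constant of $w$. Indeed, $w=w_1/w_2$ with $w_i\in A_1$ by \cite{J}. Each
$w_i$ is comparable to its maximal function, whose logarithm has BMO norm at most
an absolute constant by \cite{CR}.

The second step stores the missing length in small zigzags.

\begin{lem}\label{lem:corr}
Let $\xi\mapsto a_\xi$ be a map from a finite simplicial complex to the complex
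BMO functions, which is affine on each simplex. Assume that $\re a_\xi\in
L_\infty$, and that $a_\xi\in\mS$ with chord-arc constant at most $K$, for all
$\xi$. Set $u_\xi:=\re a_\xi-\essup\re a_\xi$ and $U:=\max_\xi\|u_\xi\|_\infty$.
Then there is a measurable function $\omega:\R\to\{-1,1\}$, independent of $\xi$,
such that
$$
  \tilde b_\xi:=\im a_\xi+\omega\arccos(e^{u_\xi})
$$
belongs to $\mM$ for all $\xi$, with chord-arc constant at most $2Ke^U$.
\end{lem}

\begin{proof}
Let $F_\xi:=\exp(u_\xi+i\im a_\xi)$ and $v_\xi:=(e^{-2u_\xi}-1)^{1/2}$. Then
$$
  e^{i\tilde b_\xi}=(1+i\omega v_\xi)F_\xi,\qquad0\le v_\xi\le e^U,\qquad
  |v_\xi F_\xi|\le1,
$$
and $|\av{F_\xi}I|\ge\lambda:=e^{-U}/K$ for all $I$. We shall choose $\omega$ so
that
\begin{equation}\label{eq:corr}
  \Big|\im\frac{\av{\omega v_\xi F_\xi}I}{\av{F_\xi}I}\Big|\le\frac12
  \qquad\text{for all $\xi$ and all intervals $I$.}
\end{equation}
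Then $\av{e^{i\tilde b_\xi}}I/\av{F_\xi}I$ has real part at least $1/2$, which
gives the chord-arc bound. The principal logarithm of this quotient is continuous
in $I$. As $I$ shrinks to almost any point, it tends to the principal logarithm of
$1+i\omega v_\xi$, which is $-u_\xi+i\omega\arccos(e^{u_\xi})$. So $i\tilde b_\xi$
is the branch of the logarithm used to define $\mS$, and $\tilde b_\xi\in\mM$.

Put $\eta:=\lambda e^{-U}/6$. Call $I$ {\em good} if
$\av{|F_\xi-\av{F_\xi}I|}I\le\eta$ for all $\xi$. On a good interval,
\eqref{eq:corr} holds for any $\omega$. Indeed, replacing $F_\xi$ by $\av{F_\xi}I$
in the numerator makes the quotient real, and changes it by at most
$e^U\eta/\lambda=1/6$.

Each $a_\xi$ is a convex combination of finitely many fixed functions, and the
exponential is $1$-Lipschitz on the left half plane. By Lebesgue's differentiation
theorem, for almost every $x$ there is a least integer $n(x)\ge0$ such that all
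intervals $I\ni x$ with $|I|<2^{-n(x)}$ are good. The set $\{n(x)>n\}$ is a union
of intervals, so it is measurable. Cut each set $\{n(x)=n\}$ into pieces of
diameter at most $\eta2^{-n}$. This gives a countable partition of almost all of
$\R$.

Let $E$ be one of the pieces. The family $\{v_\xi F_\xi\}$ is compact in $L_1(E)$,
by dominated convergence. The Rademacher functions tend to zero weak$^*$ in
$L_\infty$, hence uniformly on this family. We take for $\omega$ on $E$ one of them
with
$$
  \Big|\int_E\omega v_\xi F_\xi\,dx\Big|\le\eta|E|\qquad\text{for all }\xi.
$$
If $I$ is not good, then every piece which meets $I$ has diameter at most
$\eta|I|$. Those not contained in $I$ cover at most $2\eta|I|$ of $I$. Thus
$|\av{\omega v_\xi F_\xi}I|\le3\eta\le\lambda/2$, and \eqref{eq:corr} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\mM$]
Let $\xi\mapsto b_\xi$ be continuous from $S^m$ to $\mM$. By Lemma~\ref{lem:open}
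and compactness, the chord-arc constants are bounded by some $K$. The coefficients
$\mu_\xi:=\Sigma(ib_\xi)$ depend continuously on $\xi$, and
$\|\mu_\xi\|_\infty\le k<1$, $\|\mu_\xi\|_C\le M$ with $k$ and $M$ depending only
on $K$. The quotient of any two numbers $|\gamma^{\mu_\xi}[I]|$ is at most $K$. So
$\mu_\xi$ satisfies $(P_q)$ for every $q\in\R$, with constant $K^{|q|}$.

(i) Let $Q\ge2$. We repeat the construction in the proof of
Theorem~\ref{thm:coeff}. By Theorem~\ref{thm:est}(a), if the triangulation is fine
enough, the segments from $\mu_\xi$ to $\nu_\xi$ satisfy $(P_{\pm2Q})$ with a
constant depending on $K$ and $Q$, and $(P_4)$ with a constant depending only on
$K$. The bounds $k$ and $M$ hold on them by convexity. Define the depth by
\eqref{eq:majorant}. By Theorem~\ref{thm:est}(b), if $N$ is large, all
$\nu_\xi^{t,N}$ satisfy $(P_{\pm Q})$ with a constant depending on $K$ and $Q$, and
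$(P_2)$ with a constant depending only on $K$.

Apply $\Lambda$ to these homotopies and use Lemma~\ref{lem:PR}. We obtain a
continuous extension $\xi\mapsto a_\xi^0\in\mS$ of $ib_\xi$ to the ball $B^{m+1}$.
It satisfies $\exp(Q\re a_\xi^0)\in A_2$, and the corresponding embeddings satisfy
$(R_2)$ with a constant $C_0(K)$ which is independent of $Q$.

(ii) Let $\delta$ be given by Lemma~\ref{lem:open} for $p=2$ and $C_0$, and fix
$Q>2C_*/\delta$. Triangulate the ball so finely that $a_\xi^0$ varies by less than
$\delta/2$ on each simplex. At each boundary vertex set $a_\xi:=ib_\xi$. At each
interior vertex, use \eqref{eq:GJ} to choose a function $a_\xi$ with bounded real
part and $\|a_\xi-a_\xi^0\|_*\le C_*/Q<\delta/2$. Extend $a_\xi$ affinely to the
simplices. Then $\|a_\xi-a_\xi^0\|_*<\delta$ on the whole ball. By
Lemma~\ref{lem:open}, $a_\xi\in\mS$, with uniformly bounded chord-arc constants. On
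$S^m$ we have $\re a_\xi=0$, and the segment from $b_\xi$ to $\im a_\xi$ lies in
$\mM$.

(iii) Apply Lemma~\ref{lem:corr}. The map $\xi\mapsto u_\xi$ is continuous into
$L_\infty$, so $\xi\mapsto\tilde b_\xi$ is continuous from the ball to $\mM$. On
$S^m$ it equals $\im a_\xi$, since $u_\xi=0$ there. Hence $\xi\mapsto b_\xi$ is
homotopic to a constant in $\mM$. The case $m=0$ is path connectedness. As $\mM$ is
open, it is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Take $\mu:=\Sigma(ib)$, $c_J:=\mu_J^*$ and $a_t^0:=\Lambda(\mu^{t,N})$, and follow
the preceding proof on the interval $[0,N+1]$. The numbers $k$, $M$, $C_0$,
$\delta$, $Q$ and $N$ depend, in turn, only on $K$. So does the Lipschitz constant
of $a_t^0$, by \eqref{eq:path} and Proposition~\ref{prop:trace}. In (ii) we may
therefore use equally spaced vertices, whose number depends only on $K$. By
\eqref{eq:GJ}, the real parts at the vertices are bounded in terms of $K$.

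Lemma~\ref{lem:corr} gives a path from $0$ to $b$ whose chord-arc constants are
bounded in terms of $K$. Since $\arccos e^u$ is H\"older continuous of order $1/2$
for $u\le0$, its modulus of continuity depends only on $K$. By
Lemma~\ref{lem:open} we can replace it by an inscribed polygon with a number of
sides depending only on $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
For $0\le t\le1$, let $\ell_t$ be a primitive of $|\gamma'|^t$. Then
$\ell_{t'}\circ\ell_t^{-1}$ is $L^{|t-t'|}$-bi-Lipschitz. Write
$\gamma=z\circ\ell_1$, where $z$ is an arc-length parametrization with chord-arc
constant at most $L^2$. Let $b_t$ be the path of Theorem~\ref{thm:quant} for $z$,
and let $z_t$ be a primitive of $e^{ib_t}$. By \eqref{eq:open},
$|z_{t'}[I]|/|z_t[I]|=1+O(|t-t'|)$ for all $I$, with a constant depending only on
$L$. Take for $\gamma_j$ first the $\ell_t$ and then the $z_t\circ\ell_1$, at
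closely spaced times.
\end{proof}

\section{An application to real equations}\label{sec:real}

Solvability of the $L_p$ Dirichlet problem means, as usual, that the
non-tangential maximal function of the solution with datum $\varphi\in C_c(\R)$
has $L_p$ norm at most $C\|\varphi\|_p$. It is equivalent to the absolute
continuity of elliptic measure together with the scale invariant reverse H\"older
inequality, with the dual exponent $p'$, for its density. See \cite{Ke}.

\begin{proof}[Proof of Corollary~\ref{cor:real}]
For $A=(a_{ij})$ as in the statement, set
$$
  \mu_A:=\frac{a_{22}-a_{11}-2ia_{12}}{2+a_{11}+a_{22}}
$$
in the upper half plane, and extend it by $\mu_A(\bar z)=\overline{\mu_A(z)}$. This
formula is a diffeomorphism from the positive symmetric matrices of determinant
one onto the unit disk, which sends $I$ to $0$. So $A\mapsto\mu_A$ is a
homeomorphism from our class of coefficients onto $\mU\cap\mC^{\rm sym}$.

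The map $f=f^{\mu_A}$ preserves the upper half plane, and the solutions of
${\rm div}A\nabla u=0$ are the functions $h\circ f$ with $h$ harmonic
\cite[Ch.~16]{AIM}. Hence elliptic measure is the pullback of harmonic measure by
$f$. By (Q1), the elliptic measure of a set $E\subset I$, with pole at
$x_I+i|I|$, is comparable to $|f(E)|/|f(I)|$. Thus the $L_p$ Dirichlet problem is
solvable if and only if $\mu_A\in\mG_{p'}$. Apply Theorem~\ref{thm:coeff} with
$\mV=\mC^{\rm sym}$.
\end{proof}

\end{document}
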